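\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathbb I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\rp}{\mathrm p}
\newcommand{\rr}{\mathrm r}
\newcommand{\re}{\mathrm e}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Dom}{Dom}

\begin{document}

\title{Hydrodynamic limit for a disordered quantum harmonic crystal in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

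\begin{abstract}
We derive the Euler equations for an unpinned lattice of quantum harmonic oscillators with random masses in any dimension $d\ge1$. Under hyperbolic scaling, and for almost every realization of the masses, the elongation, momentum and energy fields converge in mean square, and the temperature profile does not move. This was known for $d=1$ and independent masses with a smooth density, and Hannani and Huveneers predicted it for $d\ge2$. Our theorem allows every non-constant law with compact support in $(0,\infty)$, as well as correlated masses. The proof does not use Anderson localization. We show instead, by comparing two crystals that differ in a single mass, that the asymptotic velocity of the waves is zero whatever the spectral type. The same argument shows that the Anderson model on $\Z^d$ with bounded non-constant i.i.d.\ potential has no ballistic transport, in any dimension and at any strength of disorder.
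\end{abstract}

\section{Introduction}

A hydrodynamic limit is a law of large numbers for the conserved fields of a large system: on long scales of space and time, these fields should solve a closed system of partial differential equations. For deterministic dynamics the difficulty is to close the equations. The relative entropy method does so by means of an ergodic property, which is either supplied by a noise \cite{OVY} or assumed \cite{NY}. Integrable systems lack this property and usually lead to infinitely many equations; see \cite{AN} for a recent theorem on the Toda lattice.

The harmonic chain with random masses is an exception. It is integrable, yet three equations suffice. Bernardin, Huveneers and Olla \cite{BHO} proved this for the classical chain, and Hannani \cite{H} for the quantum chain. Both papers treat averages in a locally Gibbs state. Hannani and Huveneers \cite{HH} then obtained convergence in mean square and allowed more general initial states. All three works assume $d=1$ and i.i.d.\ masses with a smooth density, because they freeze the thermal energy by means of Anderson localization. In dimension three the modes of a weakly disordered crystal are expected to be extended. The introduction of \cite{HH} predicts that the Euler equations hold in higher dimensions nonetheless, since diffusion is invisible on the hyperbolic scale, and notes that a full proof may be out of reach.

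We prove this prediction. The crystal has scalar displacements, free boundary conditions, and the formal Hamiltonian
\[
H_n=\sum_{x\in\{1,\dots,n\}^d}\frac{p_x^2}{2m_x}+\frac12\sum_{\{x,x'\}:\,|x-x'|=1}(q_x-q_{x'})^2 .
\]
With $\bar m=\E m_0$, the macroscopic equations on $\cO=[0,1]^d$ are
\begin{equation}\label{euler}
\partial_t\rr=\frac1{\bar m}\nabla_y\rp,\qquad
\partial_t\rp=\operatorname{div}_y\rr,\qquad
\partial_t\re=\frac1{\bar m}\operatorname{div}_y(\rp\,\rr),
\end{equation}
and the normal component of $\rr$ vanishes on the boundary. Theorems \ref{main} and \ref{gibbs} establish \eqref{euler} in every dimension, in mean square and uniformly on compact time intervals. They contain the main theorem of \cite{H}. Even for $d=1$ they cover further cases: two-valued masses, correlated masses, and mechanical profiles that are only square integrable. We also show that local equilibrium propagates in the sense of relative entropy.

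The main step is Theorem \ref{noballistic}: in the infinite crystal, a wave issued from one point has mean square displacement $o(t^2)$. The idea is as follows. By stationarity and the mean ergodic theorem, a wave in a typical medium has an asymptotic velocity, and this velocity is the same in the remote past and in the remote future. Now change one mass. The new medium is again typical, so it has the same property. It is also the old medium with one extra scatterer, and scattering should alter velocities. We show that, together with time reversal symmetry, these two facts force the velocity to be zero.

The argument applies equally to the Anderson model. There, absence of ballistic motion is known for pure point spectrum by a theorem of Simon \cite{S90}. For weak disorder in dimension three, the kinetic limit for random masses \cite{LS} and the diffusive limit for the Anderson model \cite{ESY} send the disorder to zero as the time grows. For the Anderson model with uniformly distributed potential, recent preprints announce pure point spectrum in $d=2$ \cite{O2}, and absolutely continuous spectrum at weak disorder in $d\ge3$ \cite{O3}. We use none of these results, and we know of no earlier proof of the bound $o(t^2)$ at fixed weak disorder in $d\ge3$.

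Several tools are borrowed. The splitting of the energy into a mechanical and a thermal part, and the second conserved quantity used in Section \ref{wave}, come from \cite{BHO}. The diagonalization of the locally Gibbs state, and the local expansion of its covariance, follow \cite{H}. The Hilbert space of covariant operators is the usual setting of linear response theory \cite{BES,KM}, and asymptotic velocities are surveyed in \cite{DMY}. Varying one random variable and applying rank one perturbation theory is the method of Simon and Wolff \cite{SW}. Jak\v si\'c and Last \cite{JL} used it to compare cyclic subspaces and prove simplicity of the singular spectrum, and theirs is the closest argument to ours. What we add is the comparison of the forward and backward velocities of two media, which also controls the absolutely continuous spectrum.

\begin{remark}
Some disorder is necessary: for equal masses and a non-constant temperature, the third equation in \eqref{euler} fails in general \cite[Section 1.1]{BHO}. Our proof gives no rate of convergence. In particular it says nothing about times $n^a$ with $a>1$, at which localization still freezes the temperature when $d=1$ \cite{BHO,H}.
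\end{remark}

\section{Model Description and Results}

We use the following notation.
\begin{itemize}
\item $\Lambda_n=\{1,\dots,n\}^d$, and $\hat\jmath$ is the $j$-th unit vector of $\Z^d$.
\item $\I=\Z^d\times\{0,\dots,d\}$. The index $(x,0)$ stands for the site $x$, and $(x,j)$ with $j\ge1$ for the bond from $x$ to $x+\hat\jmath$. For $\alpha=(x,j)$ we put $x_\alpha=x$. The set $\I_n\subset\I$ consists of the sites of $\Lambda_n$ and the bonds with both ends in $\Lambda_n$.
\item For vectors, $(a,a')_n=n^{-d}\,a\cdot a'$ and $\|a\|_n^2=(a,a)_n$. For matrices, $\|F\|$ is the operator norm and $\|F\|_{2,n}^2=n^{-d}\sum_{\alpha,\alpha'}|F(\alpha,\alpha')|^2$.
\item For $g\in C(\cO)$, $G$ is the diagonal matrix with entries $g(x_\alpha/n)$, $\alpha\in\I_n$.
\item Constants $C,c>0$ do not depend on $n$ or on $t\in[-T,T]$.
\end{itemize}

\paragraph{Masses.}
Let $0<m_-<m_+<\infty$ and $\Omega=[m_-,m_+]^{\Z^d}$, with the shifts $(\mathsf s_ym)_x=m_{x+y}$. We assume that the law $\mathbb P$ of the masses satisfies:
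\begin{itemize}
\item[(M1)] $\mathbb P$ is stationary and ergodic.
\item[(M2)] Almost surely, the conditional law of $m_0$ given $(m_x)_{x\ne0}$ is not a Dirac mass.
\end{itemize}
Both conditions hold for i.i.d.\ masses with any non-constant law.

\paragraph{Dynamics.}
The Hilbert space is $L^2(\R^{\Lambda_n}/\R\mathbf 1)$, so that wave functions depend on $q\in\R^{\Lambda_n}$ only up to a global translation. The momentum is $p_x=-i\partial/\partial q_x$. For a bond $(x,j)\in\I_n$, the elongation $r_{x,j}$ is multiplication by $(\nabla q)_{x,j}=q_{x+\hat\jmath}-q_x$; for other bonds we set $r_{x,j}=0$. Thus $\sum_xp_x=0$, and for $d=1$ this is the setting of \cite{H}. Put
\[
e_x=\frac{p_x^2}{2m_x}+\frac12\sum_{j=1}^dr_{x,j}^2,\qquad H_n=\sum_{x\in\Lambda_n}e_x,\qquad a(t)=e^{itH_n}ae^{-itH_n}.
\]
Let $M$ be the diagonal matrix of the masses, and collect the observables in the vector $u=(M^{-1/2}p,r)$, indexed by $\I_n$. Then $H_n=\frac12u\cdot u$ and $[u_\alpha,u_{\alpha'}]=iL_n(\alpha,\alpha')$, where
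\[
L_n=\begin{pmatrix}0&-B^{\mathsf T}\\ B&0\end{pmatrix},\qquad B=\nabla M^{-1/2}.
\]
The matrix $L_n$ is real and antisymmetric, and $\|L_n\|\le C$. The Heisenberg equations give
\begin{equation}\label{flow}
u(t)=e^{tL_n}u .
\end{equation}
The kernel of $L_n$ is $\R M^{1/2}\mathbf 1\oplus\ker\nabla^{\mathsf T}$, so that
\begin{equation}\label{constraint}
a\cdot u=0\qquad\text{for all }a\in\ker L_n .
\end{equation}
The same block formula on all of $\Z^d$ defines a bounded operator $L$ on $\ell^2(\I)$, and $L_n$ is its compression to $\I_n$. We also need the operator $A=M^{-1/2}(-\Delta)M^{-1/2}$ on $\ell^2(\Z^d)$, which is the site block of $-L^2$. Its kernel is trivial.

\paragraph{Macroscopic equations.}
Let $\bar p\in L^2(\cO)$ with $\int\bar p=0$, let $\bar r=\nabla_y\bar q$ with $\bar q\in H^1(\cO)$, and let $\theta\in L^1(\cO)$. When $d=1$, every $\bar r\in L^2$ has this form. Let $\mathrm q$ be the finite energy solution of $\bar m\,\partial_t^2\mathrm q=\Delta_y\mathrm q$ with Neumann boundary conditions and data $\mathrm q(0)=\bar q$, $\bar m\,\partial_t\mathrm q(0)=\bar p$. Set
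\begin{equation}\label{solution}
U(t)=(\rp,\rr)(\cdot,t)=(\bar m\,\partial_t\mathrm q,\nabla_y\mathrm q)(\cdot,t),\qquad
\re=\frac{\rp^2}{2\bar m}+\frac{|\rr|^2}2+\theta .
\end{equation}
The map $t\mapsto U(t)$ is continuous in $L^2$ and conserves $\int(\rp^2/\bar m+|\rr|^2)$. The triple $(\rr,\rp,\re)$ solves \eqref{euler}. It does so classically when the data are finite sums of Neumann eigenfunctions, and hence weakly in general.

\paragraph{Initial states.}
Let $\rho_n$ be density matrices with $\Tr\rho_nH_n<\infty$. They may depend on the masses. Write $\av a=\Tr\rho_na$ and
\[
\bar u=\av u,\qquad \tilde u=u-\bar u,\qquad \Gamma(\alpha,\alpha')=\av{\tilde u_\alpha\tilde u_{\alpha'}},\qquad \tilde e_x=\frac12\sum_{\alpha:\,x_\alpha=x}\tilde u_\alpha^2 .
\]
We consider the following assumptions.
\begin{itemize}
\item[(A1)] $\|\bar u-S_n(\bar p,\bar r)\|_n\to0$. Here $S_n(\rp,\rr)\in\R^{\I_n}$ has entries $\sqrt{m_x}\,[\rp]_x/\bar m$ at $(x,0)$ and $[\rr_j]_x$ at $(x,j)$, and $[f]_x$ is the average of $f$ over the cell $\prod_j[\frac{x_j-1}n,\frac{x_j}n]$.
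\item[(A2)] $n^{-d}\sum_xg(x/n)\av{\tilde e_x}\to\int g\theta$ for every $g\in C(\cO)$.
\item[(A3)] $\sup_n\|\Gamma\|_{2,n}<\infty$.
\item[(A4)] $\Tr\rho_nH_n^2<\infty$, and the fourth cumulants
\[
\kappa_{1234}=\av{\tilde u_1\tilde u_2\tilde u_3\tilde u_4}-\Gamma_{12}\Gamma_{34}-\Gamma_{13}\Gamma_{24}-\Gamma_{14}\Gamma_{23}
\]
satisfy $\sum|\kappa_{1234}|^2=o(n^{2d})$. The labels $1,\dots,4$ abbreviate indices in $\I_n$.
\end{itemize}
The first two fix the initial profiles, and the last two are mild forms of decay of correlations. The empirical fields are
\[
\big(\mathcal R^j_n,\mathcal P_n,\mathcal E_n\big)(g,t)=\frac1{n^d}\sum_{x\in\Lambda_n}g\Big(\frac xn\Big)\big(r_{x,j},p_x,e_x\big)(nt),
\]
and their macroscopic counterparts are $(\mathcal R^j,\mathcal P,\mathcal E)(g,t)=\int_\cO g(y)(\rr_j,\rp,\re)(y,t)\,dy$.

\begin{theorem}\label{main}
Let $d\ge1$ and assume {\rm(M1)} and {\rm(M2)}. There is a set $\Omega_*$ with $\mathbb P(\Omega_*)=1$ such that the following holds for all $m\in\Omega_*$. If the states $\rho_n$ satisfy {\rm(A1)--(A3)}, then for all $g\in C(\cO)$, $T>0$ and $\mathcal Z\in\{\mathcal R^1,\dots,\mathcal R^d,\mathcal P,\mathcal E\}$,
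\begin{equation}\label{mean}
\lim_{n\to\infty}\sup_{|t|\le T}\big|\av{\mathcal Z_n(g,t)}-\mathcal Z(g,t)\big|=0 .
\end{equation}
If they also satisfy {\rm(A4)}, then
\begin{equation}\label{square}
\lim_{n\to\infty}\sup_{|t|\le T}\big\langle\big(\mathcal Z_n(g,t)-\mathcal Z(g,t)\big)^2\big\rangle=0 .
\end{equation}
\end{theorem}

Let $\beta\in C(\cO)$ be strictly positive, and let $b$ be the diagonal matrix with entries $\beta(x_\alpha/n)$. The locally Gibbs state centered at $w\in\R^{\I_n}$ is
\begin{equation}\label{localgibbs}
\rho_{w,\beta}=Z^{-1}e^{-H_{w,\beta}},\qquad H_{w,\beta}=\tfrac12(u-w)\cdot b\,(u-w).
\end{equation}
We write $\mathrm{Ent}(\rho\,|\,\rho')=\Tr\rho(\log\rho-\log\rho')$ for the relative entropy.

\begin{theorem}\label{gibbs}
Assume {\rm(M1)} and {\rm(M2)}, and let $m\in\Omega_*$. Let $\rho_n=\rho_{w_n,\beta}$, where $\|w_n-S_n(\bar p,\bar r)\|_n\to0$. Then {\rm(A1)--(A4)} hold with $\theta(y)=\mathrm f(\beta(y))$, where
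\begin{equation}\label{f}
\mathrm f(\beta)=\E\Big\langle\delta_0,\frac{\sqrt A}2\coth\Big(\frac{\beta\sqrt A}2\Big)\delta_0\Big\rangle .
\end{equation}
Hence \eqref{mean} and \eqref{square} hold. Moreover, for every $T>0$,
\begin{equation}\label{entropy}
\lim_{n\to\infty}\sup_{|t|\le T}\frac1{n^d}\mathrm{Ent}\big(e^{-intH_n}\rho_ne^{intH_n}\,\big|\,\rho_{S_nU(t),\beta}\big)=0 .
\end{equation}
\end{theorem}

For continuous profiles one may build $w_n$ from the values at $x/n$ instead of the cell averages. For $d=1$ this gives exactly the initial state of \cite{H}. Both theorems rest on part (i) of the next result.

\begin{theorem}\label{noballistic}
Let $d\ge1$.
\begin{itemize}
\item[(i)] Under {\rm(M1)} and {\rm(M2)}, as $t\to\infty$,
\[
\sigma(t)^2:=\E\sum_{j=0}^d\sum_{\alpha\in\I}|x_\alpha|^2\,\big|e^{tL}(\alpha,(0,j))\big|^2=o(t^2).
\]
\item[(ii)] Let $(V_x)_{x\in\Z^d}$ be a bounded real stationary field satisfying {\rm(M2)}, for instance a bounded non-constant i.i.d.\ field. Then, as $t\to\infty$,
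\[
\E\sum_{x\in\Z^d}|x|^2\,\big|\langle\delta_x,e^{-it(-\Delta+V)}\delta_0\rangle\big|^2=o(t^2).
\]
\end{itemize}
\end{theorem}

\begin{remark}
The proof of Theorem \ref{main} uses the dynamics only through \eqref{flow}. It therefore applies without change to the classical crystal, with probability measures in place of density matrices.
\end{remark}

Section \ref{prelim} defines $\Omega_*$ and verifies (A1), (A3) and (A4) for locally Gibbs states. Section \ref{wave} treats elongation and momentum, and Section \ref{zero} verifies (A2). These three sections use only (M1). Section \ref{ballistic}, which can be read independently, proves Theorem \ref{noballistic}. Section \ref{energy} deduces the limit for the energy and \eqref{entropy}.

\section{Preliminary Bounds}\label{prelim}

\subsection{Averages over the masses}

\begin{lemma}\label{ergodic}
There is a set $\Omega_*$ of full measure such that, for all $m\in\Omega_*$, $F\in C(\Omega)$ and $g\in C(\cO)$,
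\[
\frac1{n^d}\sum_{x\in\Lambda_n}g(x/n)F(\mathsf s_xm)\to\E F\int_\cO g .
\]
\end{lemma}

\begin{proof}
Apply the multiparameter pointwise ergodic theorem \cite[Chapter 6]{Kr} to the increasing boxes $\prod_j(0,na_j]$, with rational $a_j>0$, and to each $F$ in a countable dense subset of $C(\Omega)$. By inclusion and exclusion, the claim holds almost surely for these $F$ and for all step functions $g$ built on rational boxes. Uniform approximation of $F$ and $g$ gives the general case.
\end{proof}

Except in Section \ref{ballistic}, a configuration $m\in\Omega_*$ is fixed from now on.

\begin{lemma}\label{sampling}
Let $g\in C(\cO)$, $U=(\rp,\rr)\in L^2(\cO;\R^{1+d})$ and $w=S_nU$. Then $\|w\|_n\le C\|U\|_{L^2}$ and, uniformly for $U$ in compact subsets of $L^2$,
\begin{gather*}
\frac1{n^d}\sum_{x:\,(x,j)\in\I_n}g(x/n)w_{x,j}\to\int g\,\rr_j\quad(j\ge1),\qquad
\frac1{n^d}\sum_{x\in\Lambda_n}g(x/n)\sqrt{m_x}\,w_{x,0}\to\int g\,\rp,\\
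(w,Gw)_n\to\int g\Big(\frac{\rp^2}{\bar m}+|\rr|^2\Big).
\end{gather*}
\end{lemma}

\begin{proof}
The bound is Jensen's inequality. For continuous $U$ the limits follow from Lemma \ref{ergodic} with $F=1$ and $F=m_0$. All the functionals involved are Lipschitz on bounded subsets of $L^2$, uniformly in $n$. The convergence therefore extends to $L^2$ and is uniform on compact sets.
\end{proof}

\subsection{Modes of the clean crystal}

For $k\in\{0,1,\dots\}^d$ let $\phi_k(y)=\prod_j\cos(\pi k_jy_j)$. These are the Neumann eigenfunctions of $\cO$, and their span is dense in $L^2$ and in $H^1$. The vectors $\phi_k^n(x)=\phi_k\big((x-\frac12\mathbf 1)/n\big)$, $k\in\{0,\dots,n-1\}^d$, form an orthogonal basis of $\R^{\Lambda_n}$, with $2^{-d}\le\|\phi^n_k\|_n^2\le1$. They satisfy
\begin{equation}\label{clean}
\nabla^{\mathsf T}\nabla\phi_k^n=\lambda_k^n\phi_k^n,\qquad
\lambda_k^n=4\sum_j\sin^2\frac{\pi k_j}{2n}\ge\frac{4|k|^2}{n^2}.
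\end{equation}
For fixed $k$ we have $n^2\lambda_k^n\to\pi^2|k|^2$ and, uniformly over $\I_n$,
\begin{equation}\label{consistent}
\phi_k^n(x)=[\phi_k]_x+O(1/n),\qquad n(\nabla\phi_k^n)_{x,j}=[\partial_j\phi_k]_x+O(1/n).
\end{equation}

\subsection{Density operator diagonalization}

Let $L_n^\beta=b^{1/2}L_nb^{1/2}$, and let $P$ be the orthogonal projection onto its kernel. Define the even function
\[
h(\gamma)=\frac\gamma2\coth\frac\gamma2\quad(\gamma\ne0),\qquad h(0)=0 .
\]
It is locally bounded, and discontinuous at $0$.

\begin{lemma}\label{diag}
The state $\rho_{w,\beta}$ is well defined and Gaussian. Its von Neumann entropy is finite and does not depend on $w$. Its mean and covariance are
\begin{equation}\label{moments}
\bar u=w-b^{-1/2}Pb^{1/2}w,\qquad \Gamma=b^{-1/2}h(iL_n^\beta)b^{-1/2}+\frac i2L_n .
\end{equation}
The states of Theorem \ref{gibbs} satisfy {\rm(A1)}, {\rm(A3)} and {\rm(A4)}.
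\end{lemma}

\begin{proof}
Let $B_\beta$ be the lower left block of $L_n^\beta$. It is obtained from $\nabla$ by multiplying on both sides by positive diagonal matrices, so it has rank $n^d-1$. Take a singular value decomposition $B_\beta\psi_k=\gamma_k\chi_k$, $B_\beta^{\mathsf T}\chi_k=\gamma_k\psi_k$, with $\gamma_k>0$ for $1\le k<n^d$. Seen in $\R^{\I_n}$, the vectors $\psi_k,\chi_k$ are an orthonormal basis of $\Ran(1-P)$. Put
\[
\mathfrak p_k=\psi_k\cdot b^{1/2}(u-w),\qquad \mathfrak r_k=\chi_k\cdot b^{1/2}(u-w).
\]
Then $[\mathfrak r_k,\mathfrak p_l]=i\gamma_k\delta_{kl}$, and the other commutators vanish. The $\mathfrak r_k$ are affine coordinates on $\R^{\Lambda_n}/\R\mathbf 1$, and $\mathfrak p_k$ equals $-i\gamma_k\partial/\partial\mathfrak r_k$ plus a constant. By \eqref{constraint}, $Pb^{1/2}u=0$. Hence
\begin{equation}\label{expand}
b^{1/2}(u-w)=-Pb^{1/2}w+\sum_k(\mathfrak p_k\psi_k+\mathfrak r_k\chi_k),
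\end{equation}
and $H_{w,\beta}$ equals $\frac12\sum_k(\mathfrak p_k^2+\mathfrak r_k^2)$ plus a constant.

Thus $\rho_{w,\beta}$ is unitarily equivalent to the thermal state, at temperature one, of independent oscillators with frequencies $\gamma_k$. These frequencies do not depend on $w$. The state is centered and Gaussian in the variables $\mathfrak p_k,\mathfrak r_k$. It satisfies $\av{\mathfrak p_k^2}=\av{\mathfrak r_k^2}=h(\gamma_k)$, and all other symmetrized second moments vanish. Together with \eqref{expand} and the commutation relations, this gives \eqref{moments}.

Wick's rule gives $\kappa=0$, hence (A4). By \eqref{moments}, $\|\Gamma\|\le C$, hence (A3). For (A1), note that $Pb^{1/2}$ vanishes on $\Ran L_n$. It therefore suffices to show that the $\|\cdot\|_n$-distance from $S_n(\bar p,\bar r)$ to
\[
\Ran L_n=(M^{1/2}\mathbf 1)^\perp\oplus\Ran\nabla
\]
tends to zero. For the site component this follows from Lemma \ref{sampling} with $g=1$, since $\int\bar p=0$. For the bond component it follows from \eqref{consistent} when $\bar q$ is a finite combination of the $\phi_k$, and then in general by density in $H^1$.
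\end{proof}

\section{Wave Equation}\label{wave}

\begin{proposition}\label{homog}
Under {\rm(A1)}, $\ \sup_{|t|\le T}\|e^{ntL_n}\bar u-S_nU(t)\|_n\to0$.
\end{proposition}

\begin{proof}
\emph{Step 1. Reduction to one mode.}
Since $e^{ntL_n}$ is orthogonal, we may replace $\bar u$ by $S_nU(0)$. The linear maps $U(0)\mapsto e^{ntL_n}S_nU(0)-S_nU(t)$ are bounded from $L^2$ to $\|\cdot\|_n$, uniformly in $n$ and $t$. By density and linearity we may thus assume that $\mathrm q=c(t)\phi_k$, where $\bar m\ddot c=-\pi^2|k|^2c$. Put $\varphi=\phi_k^n$ and
\[
a(t)=\big(\dot c(t)M^{1/2}\varphi,\ c(t)\,n\nabla\varphi\big),\qquad \eta(t)=a(t)-e^{ntL_n}a(0).
\]
By \eqref{consistent}, $\|a(t)-S_nU(t)\|_n\le C/n$. It remains to prove that $\|\eta(t)\|_n\to0$ uniformly for $|t|\le T$.

\emph{Step 2. A priori bounds.}
By \eqref{clean},
\[
nL_na=\big(-c\,n^2\lambda_k^nM^{-1/2}\varphi,\ \dot c\,n\nabla\varphi\big).
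\]
Since $L_n$ commutes with the flow, it follows that $\|\eta\|_n+\|nL_n\eta\|_n\le C$. Write the site component of $\eta(t)$ as $M^{1/2}f(t)$. The bond component of $L_n\eta$ is then $\nabla f$, so
\begin{equation}\label{H1}
\|f(t)\|_n+n\|\nabla f(t)\|_n\le C .
\end{equation}
Moreover $\dot a-nL_na=(\ddot c\,M^{-1/2}(M-\bar m)\varphi,\,0)+o(1)$ in $\|\cdot\|_n$. As $L_n$ is antisymmetric, we obtain, uniformly for $|t|\le T$,
\begin{equation}\label{relenergy}
\frac12\frac d{dt}\|\eta(t)\|_n^2=\ddot c(t)\,\big(f(t),(M-\bar m)\varphi\big)_n+o(1).
\end{equation}

\emph{Step 3. Mass homogenization.}
Expand $f(t)$ in the basis $(\phi_l^n)$. By \eqref{clean} and \eqref{H1}, each coefficient is bounded by $C$, and the part with $|l|>R$ has norm at most $C/R$. Therefore
\[
\big|\big(f(t),(M-\bar m)\varphi\big)_n\big|\le C\sum_{|l|\le R}\big|\big(\phi_l^n,(M-\bar m)\phi_k^n\big)_n\big|+\frac CR .
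\]
Each term of the sum tends to zero by Lemma \ref{ergodic}. Let $n\to\infty$ and then $R\to\infty$. The right side of \eqref{relenergy} tends to zero uniformly, and $\eta(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for elongation and momentum]
For $\mathcal Z=\mathcal R^j$ or $\mathcal P$, there is a real vector $a$ with $\|a\|_n\le C$ such that
\[
\mathcal Z_n(g,t)=(a,u(nt))_n=(a,e^{ntL_n}\bar u)_n+(e^{-ntL_n}a,\tilde u)_n .
\]
The set $\{U(t):|t|\le T\}$ is compact in $L^2$. So the first term converges uniformly to $\mathcal Z(g,t)$, by Proposition \ref{homog} and Lemma \ref{sampling}. The second term has mean zero. Its variance vanishes in the limit by (A3), because for any real vector $a'$,
\begin{equation}\label{linear}
\big\langle(a',\tilde u)_n^2\big\rangle=n^{-2d}\,a'\cdot\Gamma a'\le n^{-d/2}\|a'\|_n^2\,\|\Gamma\|_{2,n}.
\end{equation}
This proves \eqref{mean} and \eqref{square} for these fields.
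\end{proof}

\section{Energy at Time Zero}\label{zero}

Let $D=iL$, a bounded self-adjoint operator on $\ell^2(\I)$. Its density of states is the finite measure $\nu_D$ defined by
\[
\int\zeta\,d\nu_D=\E\sum_{j=0}^d\zeta(D)\big((0,j),(0,j)\big).
\]

\begin{proposition}\label{A2}
The states of Theorem \ref{gibbs} satisfy {\rm(A2)} with $\theta=\mathrm f\circ\beta$.
\end{proposition}

\begin{proof}
By \eqref{moments}, $\sum_xg(x/n)\av{\tilde e_x}=\frac12\Tr\big(Gb^{-1}h(iL_n^\beta)\big)$. We shall prove that
\begin{equation}\label{trace}
\frac1{n^d}\Tr\big(Gb^{-1}\zeta(iL_n^\beta)\big)\to\int_\cO\frac{g(y)}{\beta(y)}\int\zeta(\beta(y)\gamma)\,\nu_D(d\gamma)\,dy
\end{equation}
for $\zeta=h$, and then identify the limit.

\emph{Step 1. Continuous functions.}
Let $\zeta(\gamma)=\gamma^k$. A diagonal entry of $(iL_n^\beta)^k$ is a sum over closed paths of length $k$. Since $\beta$ is uniformly continuous,
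\[
(iL_n^\beta)^k(\alpha,\alpha)=\beta(x_\alpha/n)^kD^k(\alpha,\alpha)+o(1),
\]
uniformly over the $\alpha$ at distance more than $k+1$ from the boundary. The other $O(n^{d-1})$ diagonal entries are bounded. So \eqref{trace} follows from Lemma \ref{ergodic}. All the spectra lie in a fixed compact interval, and the Weierstrass theorem extends \eqref{trace} to continuous $\zeta$.

\emph{Step 2. The jump at zero.}
The function $h_\epsilon(\gamma)=h(\gamma)\min(1,|\gamma|/\epsilon)$ is continuous. The difference $h-h_\epsilon$ is bounded uniformly in $\epsilon\le1$, and vanishes unless $0<|\gamma|<\epsilon$. The nonzero eigenvalues of $iL_n^\beta$ are the numbers $\pm\gamma_k$. By the min-max principle, the ordered singular values of $B_\beta$ are at least $c$ times those of $\nabla$. By \eqref{clean}, at most $(1+Cn\epsilon)^d$ of the $\gamma_k$ are then smaller than $\epsilon$. Replacing $h$ by $h_\epsilon$ thus changes the left side of \eqref{trace} by at most $C(\epsilon+1/n)^d$. The change in the right side vanishes as $\epsilon\to0$, by dominated convergence. This proves \eqref{trace} for $h$.

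\emph{Step 3. The limit.}
In infinite volume $D^2=B^{\mathsf T}B\oplus BB^{\mathsf T}$ and $B^{\mathsf T}B=A$. By stationarity the trace per unit volume is cyclic, so the two blocks contribute equally to each positive power:
\[
\int\gamma^{2k}\,\nu_D(d\gamma)=2\,\E\langle\delta_0,A^k\delta_0\rangle,\qquad k\ge1 .
\]
These moments determine the image of $\nu_D$ under $\gamma\mapsto\gamma^2$ away from the origin. Since $h$ is even and $h(0)=0$, we get $\int h(\beta\gamma)\,\nu_D(d\gamma)=2\,\E\langle\delta_0,h(\beta\sqrt A)\delta_0\rangle=2\beta\,\mathrm f(\beta)$.
\end{proof}

\section{Absence of Ballistic Transport}\label{ballistic}

\subsection{Asymptotic velocity}

In this section $\omega=(\omega_x)_{x\in\Z^d}$ is a stationary field with values in a compact interval, and $\mathbb S$ is a finite set. A \emph{covariant operator} is a measurable, uniformly bounded family $Y=(Y_\omega)$ of operators on $\ell^2(\Z^d\times\mathbb S)$ such that
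\[
Y_{\mathsf s_y\omega}\big((x,j),(x',j')\big)=Y_\omega\big((x+y,j),(x'+y,j')\big).
\]
Covariant operators form a $*$-algebra. The trace per unit volume $\tau(Y)=\E\sum_jY((0,j),(0,j))$ satisfies $\tau(YY')=\tau(Y'Y)$, by stationarity. For every $x$,
\[
\|Y\|_\tau^2:=\tau(Y^*Y)=\E\sum_{j\in\mathbb S}\|Y\delta_{x,j}\|^2 .
\]
In particular, $\|Y\|_\tau=0$ implies $Y=0$ almost surely.

Let $K$ be a self-adjoint covariant operator of finite range, and let $X$ be multiplication by one of the coordinates of $x$. Define the covariant operators
\[
J=i[K,X],\qquad Q_t=\frac1t\int_0^te^{isK}Je^{-isK}\,ds\quad(t\in\R\setminus\{0\}).
\]
The operator $K$ is bounded on $\Dom X$ with the graph norm. So $e^{-itK}$ preserves this domain, and there
\begin{equation}\label{position}
e^{itK}Xe^{-itK}=X+tQ_t .
\end{equation}
Since $X\delta_{0,j}=0$, it follows that
\begin{equation}\label{msd}
\E\sum_j\|Xe^{-itK}\delta_{0,j}\|^2=t^2\|Q_t\|_\tau^2 .
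\end{equation}

\begin{lemma}\label{velocity}
There are a self-adjoint covariant operator $Q$ commuting with $K$, a deterministic sequence $t_k\to\infty$, and a Borel set $\Omega_0$ of full measure, with the following properties.
\begin{itemize}
\item[(a)] $\|Q_t-Q\|_\tau\to0$ as $t\to\pm\infty$. If $Y$ is covariant and commutes with $K$, then $\tau(YJ)=\tau(YQ)$.
\item[(b)] Let $\omega\in\Omega_0$, $s\in\R$ and $z\in\{i,-i\}$. Along both sequences $t=s+t_k$ and $t=s-t_k$,
\[
e^{itK}(X/t-z)^{-1}e^{-itK}\to(Q-z)^{-1}\quad\text{strongly}.
\]
\item[(c)] Let $\omega\in\Omega_0$. Then $Q$ vanishes on $\ker K$. If the matrix of $K$ is real, then the matrix of $Q$ is purely imaginary.
\end{itemize}
\end{lemma}

We call $Q$ the asymptotic velocity of $K$.

\begin{proof}
The maps $Y\mapsto e^{isK}Ye^{-isK}$ extend to a continuous unitary group on the Hilbert space completion of the algebra for $\|\cdot\|_\tau$. By von Neumann's mean ergodic theorem, $Q_t$ converges there to the projection of $J$ onto the invariant vectors. This limit is the same for $t\to+\infty$ and for $t\to-\infty$.

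Choose $t_k\to\infty$ such that $Q_{t_k}$ and $Q_{-t_k}$ are within $2^{-k}$ of the limit, and consider the sequence
\[
Q_{t_1},\ Q_{-t_1},\ Q_{t_2},\ Q_{-t_2},\ \dots
\]
Applied to any basis vector, it has almost surely summable increments. Since $\|Q_t\|\le\|J\|$, the set $\Omega_0$ on which it converges strongly has full measure. This set is Borel and shift invariant. Let $Q$ be the strong limit on $\Omega_0$, and $Q=0$ elsewhere. Then $Q$ is covariant and self-adjoint. By dominated convergence it is also the limit in $\|\cdot\|_\tau$. The bounds
\[
\|[K,Q_t]\|\le\frac{2\|J\|}{|t|},\qquad\|Q_{t+s}-Q_t\|\le\frac{2|s|\,\|J\|}{|t+s|}
\]
show that $Q$ commutes with $K$, and that $Q_{s\pm t_k}\to Q$ strongly on $\Omega_0$ for every $s$. If $Y$ commutes with $K$, cyclicity gives $\tau(YQ_t)=\tau(YJ)$ for all $t$. This proves (a).

For (b), let $W_t=e^{itK}(X/t)e^{-itK}$. By \eqref{position}, $W_t\phi\to Q\phi$ along $t=s\pm t_k$ for every $\phi\in\Dom X$. Hence
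\[
(W_t-z)^{-1}(Q-z)\phi-\phi=(W_t-z)^{-1}(Q-W_t)\phi\to0 .
\]
The resolvents have norm at most one and $(Q-z)\Dom X$ is dense, so (b) follows.

For (c), note that $(X/t-i)^{-1}\to i$ strongly. If $K\phi=0$, then (b) gives $(Q-i)^{-1}\phi=i\phi$, that is, $Q\phi=0$. If $K$ is real, then $J$ is purely imaginary, and the complex conjugate of the matrix $Q_t$ is $-Q_{-t}$. In the limit, $\overline Q=-Q$.
\end{proof}

\subsection{Scattering by a rank one perturbation}

Let $K$ be a bounded self-adjoint operator on a Hilbert space, let $v\ne0$ be a vector, and let $K'=K+\lambda|v\rangle\langle v|$ with $\lambda\in\R\setminus\{0\}$. Let $\cV$ be the closed span of $\{K^lv:l\ge0\}$. This subspace reduces both operators, $v$ is cyclic for both restrictions to $\cV$, and $K=K'$ on $\cV^\perp$. Denote by $\mu$ and $\mu'$ the spectral measures of $v$ for $K$ and $K'$. We use the theorem of Aronszajn and Donoghue \cite[Chapter 12]{S05}:
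\begin{equation}\label{AD}
\mu_{\rm sing}\text{ and }\mu'_{\rm sing}\text{ are mutually singular;}\qquad
\mu_{\rm ac}\text{ and }\mu'_{\rm ac}\text{ are equivalent.}
\end{equation}
The next lemma says that no nonzero wave in $\cV$ passes the perturbation unchanged.

\begin{lemma}\label{scattering}
Let $t_k\to\infty$, let $a,a'$ be two vectors, and put $\varrho(t)=e^{-itK'}a'-e^{-itK}a$. Suppose that
\begin{equation}\label{matched}
\|\varrho(s+t_k)\|+\|\varrho(s-t_k)\|\to0\qquad\text{for every }s\in\R .
\end{equation}
Then $a\perp\cV$.
\end{lemma}

\begin{proof}
After projecting onto $\cV$, we may assume that $a,a'\in\cV$, and we must show that $a=0$.

\emph{Step 1. The singular part.}
The pairs $(a,a')$ satisfying \eqref{matched} form a closed subspace of $\cV\oplus\cV$. This subspace is invariant under $e^{-isK}\oplus e^{-isK'}$ for all real $s$. It is therefore invariant under the spectral projections $1_\Sigma(K)\oplus1_\Sigma(K')$, for all Borel sets $\Sigma$. The two members of any such pair have the same norm, so
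\[
\|1_\Sigma(K)a\|=\|1_\Sigma(K')a'\| .
\]
In other words, the spectral measure of $a$ for $K$ equals that of $a'$ for $K'$. By cyclicity, this measure is absolutely continuous with respect to both $\mu$ and $\mu'$. By \eqref{AD}, its singular part is zero.

\emph{Step 2. The absolutely continuous part.}
Write $a'=\zeta(K')v$ with $\zeta\in L^2(\mu')$. By Step 1, $\zeta=0$ almost everywhere for $\mu'_{\rm sing}$. Hence $\zeta\,d\mu'=\varphi(E)\,dE$, where $\varphi=\zeta\,d\mu'_{\rm ac}/dE$ has compact support. We claim that $\varphi=0$ almost everywhere for $\mu_{\rm ac}$. By applying the spectral projections onto $\{|\varphi|\le N\}$, $N\ge1$, we may assume in proving this that $\varphi$ is bounded, hence in $L^2(dE)$. Put
\[
f(s)=\langle v,e^{-isK'}a'\rangle=\int e^{-isE}\varphi(E)\,dE .
\]
We have $\frac d{ds}\big(e^{isK}\varrho(s)\big)=-i\lambda f(s)e^{isK}v$. Integrating over $[-t_k,t_k]$ and taking norms gives
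\[
\lambda^2\int\Big|\int_{-t_k}^{t_k}e^{isE}f(s)\,ds\Big|^2\mu(dE)\le\big(\|\varrho(t_k)\|+\|\varrho(-t_k)\|\big)^2\to0 .
\]
By Plancherel's theorem the inner integral converges to $2\pi\varphi(E)$ in $L^2(dE)$, and so Lebesgue almost everywhere along a subsequence. Fatou's lemma yields $\int|\varphi|^2d\mu_{\rm ac}=0$, which is the claim.

By \eqref{AD}, $\varphi$ also vanishes almost everywhere for $\mu'_{\rm ac}$, and then so does $\zeta$. Thus $a'=0$, and $\|a\|=\|a'\|=0$.
\end{proof}

\subsection{The velocity vanishes}

\begin{proposition}\label{vanish}
Let $K_0$ be a deterministic, translation invariant, real symmetric operator of finite range on $\ell^2(\Z^d\times\mathbb S)$. Let $v_x$, $x\in\Z^d$, be the translates of a real, finitely supported vector $v_0\ne0$. Suppose that the field $\omega$ satisfies {\rm(M2)}. Then the asymptotic velocity $Q$ of
\[
K_\omega=K_0+\sum_{x\in\Z^d}\omega_x|v_x\rangle\langle v_x|
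\]
satisfies $Qv_x=0$ for all $x$, almost surely.
\end{proposition}

\begin{proof}
\emph{Step 1. Two typical media.}
Let $\Omega_0$ and $(t_k)$ be as in Lemma \ref{velocity}. For almost every $(\omega_x)_{x\ne0}$, the set of values of $\omega_0$ for which $\omega\in\Omega_0$ has conditional probability one. By (M2) this set has at least two points. So for almost every $\omega\in\Omega_0$ there is $\omega'\in\Omega_0$ that differs from $\omega$ at the origin and nowhere else. Fix such a pair, write $K,Q$ and $K',Q'$ for the corresponding operators, and put $v=v_0$. Then $K'=K+\lambda|v\rangle\langle v|$ with $\lambda\ne0$. Let $\cV$ be the cyclic subspace of $v$.

\emph{Step 2. $Q$ preserves $\cV$.}
Let $\phi\in\cV^\perp$ and $z\in\{i,-i\}$, and set $a=(Q-z)^{-1}\phi$ and $a'=(Q'-z)^{-1}\phi$. By Lemma \ref{velocity}(b), along $t=s\pm t_k$,
\[
e^{-itK}a-(X/t-z)^{-1}e^{-itK}\phi\to0,\qquad
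e^{-itK'}a'-(X/t-z)^{-1}e^{-itK'}\phi\to0 .
\]
Since $\phi\in\cV^\perp$, we have $e^{-itK}\phi=e^{-itK'}\phi$ for all $t$. Subtracting the two limits gives \eqref{matched}, and Lemma \ref{scattering} shows that $a\in\cV^\perp$.

Thus $(Q-i)^{-1}$ and its adjoint $(Q+i)^{-1}$ both preserve $\cV^\perp$. They therefore commute with the projection onto $\cV$, and so does $Q$. In particular $Qv\in\cV$.

\emph{Step 3. Time reversal.}
For $l\ge0$ the number $\langle K^lv,Qv\rangle$ is real, because $K^lQ$ is self-adjoint. It is also purely imaginary, because $K^lv$ is a real vector while $Qv$ is purely imaginary by Lemma \ref{velocity}(c). So it is zero, and $Qv\perp\cV$. With Step 2 this gives $Qv_0=0$ almost surely. Covariance extends the conclusion to all $v_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noballistic}]
For (ii), take $K_0=-\Delta$, $v_x=\delta_x$ and $\omega=V$. Proposition \ref{vanish} gives $Q=0$ for each coordinate $X$. The result follows from \eqref{msd} and Lemma \ref{velocity}(a).

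For (i), take $\mathbb S=\{0,\dots,d\}$ and $\omega_x=1/m_x$. Recall that $D=iL$, so that $e^{tL}=e^{-itD}$. Let $J=i[D,X]$, and let $Q$ be the asymptotic velocity of $D$. As before, it suffices to show that $Q=0$.

Let $\Pi$ be the projection onto the bond components. It commutes with $X$ and with $D^2$, and $\Pi D+D\Pi=D$. The operator
\[
K=\Pi D^2=0\oplus\nabla M^{-1}\nabla^{\mathsf T}=\sum_x\frac1{m_x}|v_x\rangle\langle v_x|,\qquad v_x=(0,\nabla\delta_x),
\]
is of the form considered in Proposition \ref{vanish}. Its asymptotic velocity $Q_K$ therefore satisfies $KQ_K=Q_KK=0$ almost surely. Its current is
\[
J_K=i[K,X]=\Pi(DJ+JD)=(DJ+JD)\Pi .
\]
Consider $Y=\Pi QD^3\Pi=(\Pi QD\Pi)K$. It commutes with $\Pi$ and with $D^2$, hence with $K$. Lemma \ref{velocity}(a) for $K$ gives $\tau(YJ_K)=\tau(YQ_K)=0$. On the other hand, cyclicity and $QD=DQ$ give
\[
\tau(YJ_K)=\tau\big(QD^3\Pi(DJ+JD)\big)=\tau\big(QD^3(\Pi D+D\Pi)J\big)=\tau(QD^4J).
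\]
By Lemma \ref{velocity}(a) for $D$, the last expression equals $\tau(QD^4Q)=\|D^2Q\|_\tau^2$. Hence, almost surely, the range of $Q$ lies in $\ker D^2=\ker D$. By Lemma \ref{velocity}(c), $Q^2=0$. Since $Q$ is self-adjoint, $Q=0$.
\end{proof}

\section{Energy Evolution}\label{energy}

We return to a fixed $m\in\Omega_*$. For $g\in C(\cO)$ put $G_t=e^{-ntL_n}Ge^{ntL_n}$. This matrix is real and symmetric, with $\|G_t\|\le\|g\|_\infty$ and $\|G_t\|_{2,n}\le\sqrt{d+1}\,\|g\|_\infty$. By \eqref{flow},
\begin{equation}\label{decomp}
\mathcal E_n(g,t)=\tfrac12(u,G_tu)_n=\tfrac12(\bar u,G_t\bar u)_n+(G_t\bar u,\tilde u)_n+\tfrac12(\tilde u,G_t\tilde u)_n .
\end{equation}
The first term is the mechanical energy and the last is the thermal energy.

\subsection{Mechanical energy}

We have $(\bar u,G_t\bar u)_n=(e^{ntL_n}\bar u,Ge^{ntL_n}\bar u)_n$. Proposition \ref{homog} and Lemma \ref{sampling} therefore give, uniformly for $|t|\le T$,
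\begin{equation}\label{mech}
\tfrac12(\bar u,G_t\bar u)_n\to\int_\cO g(y)\Big(\frac{\rp(y,t)^2}{2\bar m}+\frac{|\rr(y,t)|^2}2\Big)dy .
\end{equation}

\subsection{Thermal energy}

The next statement takes the place of the localization estimates of \cite{BHO,H,HH}. It does not involve the initial state.

\begin{proposition}\label{frozen}
For all $g\in C(\cO)$ and $T>0$, $\ \sup_{|t|\le T}\|G_t-G\|_{2,n}\to0$.
\end{proposition}

\begin{proof}
Let $X_1,\dots,X_d$ be the coordinate operators, and define
\[
\sigma_n(s)^2=\sum_{j=1}^d\big\|[X_j,e^{sL_n}]\big\|_{2,n}^2=\frac1{n^d}\sum_{\alpha,\alpha'\in\I_n}|x_\alpha-x_{\alpha'}|^2\,\big|e^{sL_n}(\alpha,\alpha')\big|^2 .
\]

\emph{Step 1. Fixed microscopic times.}
We claim that $\sigma_n(s)\to\sigma(s)$ for each fixed $s$. We have $\|[X_j,L_n^k]\|\le kC^k$, and the same bound holds for $L$. Replacing the exponential by its Taylor polynomial of degree $N$ thus changes $\sigma_n(s)$ and $\sigma(s)$ by amounts that vanish as $N\to\infty$, uniformly in $n$.

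After this replacement, consider the sum over all $\alpha$ and over the $\alpha'$ with $x_{\alpha'}=x$. It is bounded uniformly in $x$ and $n$. If $x$ is at distance more than $N+1$ from the boundary, it equals $F_N(\mathsf s_xm)$, where $F_N\in C(\Omega)$ is the corresponding sum for $L$ at the origin. Since $\E F_N$ is the truncated version of $\sigma(s)^2$, Lemma \ref{ergodic} proves the claim.

\emph{Step 2. Subadditivity.}
The matrices $e^{sL_n}$ are orthogonal, and
\[
[X_j,e^{(s+s')L_n}]=[X_j,e^{sL_n}]e^{s'L_n}+e^{sL_n}[X_j,e^{s'L_n}].
\]
Hence $\sigma_n(s+s')\le\sigma_n(s)+\sigma_n(s')$. Moreover $\sigma_n$ is even, and $\sigma_n(s)\le C|s|$ by Duhamel's formula. Fix $s>0$, and cut a time interval of length $n|t|$ into pieces of length $s$ and a remainder. This gives
\[
\sup_{|t|\le T}\frac{\sigma_n(nt)}n\le T\,\frac{\sigma_n(s)}s+\frac{Cs}n .
\]
Let $n\to\infty$ and then $s\to\infty$. By Step 1 and Theorem \ref{noballistic}(i), the left side tends to zero.

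\emph{Step 3. Test functions.}
If $g$ is Lipschitz, then
\[
\|G_t-G\|_{2,n}=\big\|[G,e^{ntL_n}]\big\|_{2,n}\le\operatorname{Lip}(g)\,\frac{\sigma_n(nt)}n,
\]
and Step 2 applies. The general case follows by uniform approximation, because $G_t-G$ is linear in $g$ and $\|G_t-G\|_{2,n}\le2\sqrt{d+1}\,\|g\|_\infty$.
\end{proof}

\subsection{Decomposition and conclusion}

\begin{proof}[Proof of Theorem \ref{main} for the energy]
Take the average of \eqref{decomp}. The first term is given by \eqref{mech}, and the second has mean zero. For the third, the Cauchy--Schwarz inequality gives
\begin{equation}\label{thermal}
\big|\av{(\tilde u,G_t\tilde u)_n}-\av{(\tilde u,G\tilde u)_n}\big|\le\|G_t-G\|_{2,n}\,\|\Gamma\|_{2,n}.
\end{equation}
This tends to zero uniformly for $|t|\le T$, by (A3) and Proposition \ref{frozen}. By (A2), $\frac12\av{(\tilde u,G\tilde u)_n}\to\int g\theta$. Comparing with \eqref{solution} proves \eqref{mean}.

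For \eqref{square} it remains to bound the variances of the last two terms of \eqref{decomp}. Since $\|G_t\bar u\|_n\le C$, the middle term has variance $O(n^{-d/2})$ by \eqref{linear}. By the definition of $\kappa$ and the symmetry of $G_t$, the variance of $\tilde u\cdot G_t\tilde u$ is
\[
2\Tr\big(G_t\Gamma G_t\Gamma^{\mathsf T}\big)+\sum(G_t)_{12}(G_t)_{34}\,\kappa_{1234}.
\]
It is therefore at most
\[
2n^d\|G_t\|^2\,\|\Gamma\|_{2,n}^2+n^d\|G_t\|_{2,n}^2\Big(\sum|\kappa_{1234}|^2\Big)^{1/2},
\]
which is $o(n^{2d})$ uniformly in $t$, by (A3) and (A4). Dividing by $n^{2d}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gibbs}]
Assumptions (A1)--(A4) were verified in Lemma \ref{diag} and Proposition \ref{A2}, so only \eqref{entropy} remains. Put $w=S_nU(t)$, $\rho=e^{-intH_n}\rho_ne^{intH_n}$ and $\rho'=\rho_{w,\beta}$. By Lemma \ref{diag} and unitary invariance, $\rho$ and $\rho'$ have the same finite von Neumann entropy. Consequently
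\[
\mathrm{Ent}(\rho\,|\,\rho')=\Tr\rho H_{w,\beta}-\Tr\rho'H_{w,\beta}.
\]
Take $g=\beta$, so that $G=b$. By \eqref{flow},
\[
2n^{-d}\Tr\rho H_{w,\beta}=\|b^{1/2}(e^{ntL_n}\bar u-w)\|_n^2+\av{(\tilde u,G_t\tilde u)_n}.
\]
By \eqref{moments}, $\rho'$ and $\rho_n$ have the same covariance, so $2n^{-d}\Tr\rho'H_{w,\beta}\ge\av{(\tilde u,G\tilde u)_n}$. With \eqref{thermal} we obtain
\[
0\le\frac2{n^d}\mathrm{Ent}(\rho\,|\,\rho')\le\|\beta\|_\infty\|e^{ntL_n}\bar u-S_nU(t)\|_n^2+\|G_t-G\|_{2,n}\,\|\Gamma\|_{2,n}.
\]
Both terms vanish uniformly for $|t|\le T$, by Propositions \ref{homog} and \ref{frozen}.
\end{proof}

\end{document}
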